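\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\sm}{\setminus}

\title{Hamilton decompositions and hitting times in graphs with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every $\gamma>0$ there is a constant $d_0$ such that every $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\gamma)d$ decomposes into Hamilton cycles and at most one perfect matching. This proves, in a stronger form, a conjecture of Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov. It also extends the undirected case of the K\"uhn--Osthus decomposition theorem from linear degree to constant degree. We deduce that, with high probability, in the random subgraph process on such a graph the hitting time for $k$ edge-disjoint Hamilton cycles equals the hitting time for minimum degree $2k$, simultaneously for all $k\le d/2$. This answers questions of Chen, Chen, Im and Wang and of Frieze.
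\end{abstract}
\maketitle

\section{Introduction}
\subsection{Hitting time}
Fix a graph $G$ on $n$ vertices, reveal its edges in a uniformly random order, and let $G_t$ be the spanning subgraph formed by the first $t$ edges. Let $\tau_k$ be the first time at which $\delta(G_t)\ge k$, and let $\tau_{k\HC}$ be the first time at which $G_t$ has $k$ edge-disjoint Hamilton cycles. Clearly $\tau_{2k}\le\tau_{k\HC}$. For $G=K_n$, equality holds with high probability (whp) when $k=1$, by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and Bollob\'as~\cite{Bol}, and for every fixed $k$, by Bollob\'as and Frieze~\cite{BF}.

Say that an $n$-vertex graph $H$ has an \emph{optimal packing} if it contains $\lfloor\delta(H)/2\rfloor$ edge-disjoint Hamilton cycles and, when $\delta(H)$ is odd, a further edge-disjoint matching of size $\lfloor n/2\rfloor$. For any given $p=p(n)$, the random graph $G(n,p)$ whp has $\lfloor\delta/2\rfloor$ edge-disjoint Hamilton cycles~\cite{KKO,KS,KO2}. The first problem in Frieze's bibliography~\cite{Frieze} asks whether optimal packings exist throughout the process on $K_n$.

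An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, apart from the largest, have absolute value at most $\lambda$. Hitting times in such host graphs were studied for large $d$ by Frieze and Krivelevich~\cite{FK} and by Alon and Krivelevich~\cite{AK}. Chen, Chen, Im and Wang~\cite{CCIW} showed that if $d/\lambda$ exceeds a large constant, then whp $\tau_{2k}=\tau_{k\HC}$ for $k=1$ and for $k\le c\min\{d,\log n\}$. They asked whether this holds for all $k\le d/2$ when $d=\omega(\log n)$. We show that it does, already for constant degree and for any fixed spectral gap.

\begin{theorem}\label{thm:hit}
For every $\gamma>0$ there is $d_0$ with the following property. If $G$ is an $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\gamma)d$, then whp every graph $G_t$ of the process has an optimal packing. In particular, whp $\tau_{2k}=\tau_{k\HC}$ for all $1\le k\le d/2$.
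\end{theorem}

Since $\lambda\ge1$, both hypotheses hold with $\gamma=1/2$ when $d/\lambda$ is large. The case $G=K_n$ settles Frieze's problem.

\subsection{Hamilton decompositions}
The last step of the process already contains a deterministic problem. A \emph{Hamilton decomposition} of a regular graph is a partition of its edges into Hamilton cycles and at most one perfect matching. K\"uhn and Osthus~\cite{KO1,KO2} found such decompositions in robust expanders of linear degree, and Kim and Wormald~\cite{KW} found them in random regular graphs of fixed degree.

Less was known for sparse deterministic graphs. When $d/\lambda$ is a large constant, Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} found one Hamilton cycle. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL} found $(1-\eps)d/2$ edge-disjoint ones when $d/\lambda\ge C(\eps)$. They conjectured that an exact decomposition exists when $d$ is even and $d/\lambda$ exceeds an absolute constant. Under the weaker assumption $\lambda\le(1-\gamma)d$, Brada\v c and Janzer~\cite{BJ} and M\"uyesser~\cite{Muy} found one Hamilton cycle when $d$ is at least polylogarithmic in $n$. Our main result is the following.

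\begin{theorem}\label{thm:main}
For every $\gamma>0$ there is $d_0$ such that every $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\gamma)d$ has a Hamilton decomposition.
\end{theorem}

We prove it in a combinatorial form. A graph is an \emph{$h$-edge-expander} if $e(U,U^c)\ge h\min\{|U|,|U^c|\}$ for every vertex set $U$. For a digraph $H$, let $H^*$ be the bipartite graph with vertices $v^+,v^-$ for $v\in V(H)$ and an edge $u^+v^-$ for each arc $uv$. We regard an undirected edge as two opposite arcs, so for a graph $H^*$ is the bipartite double cover. A graph $H$ is a \emph{$(d,\gamma,\eps)$-expander} if all its degrees are $(1\pm\eps)d$ and $H^*$ is a $\gamma d$-edge-expander.

\begin{theorem}\label{thm:dec}
For every $\gamma>0$ and all $d$ large in terms of $\gamma$, every $(d,\gamma,0)$-expander has a Hamilton decomposition.
\end{theorem}

If $G$ is an $(n,d,\lambda)$-graph, then the second eigenvalue of $G^*$ is at most $\lambda$, so $G^*$ is a $\frac{d-\lambda}2$-edge-expander~\cite{HLW}. Thus Theorem~\ref{thm:dec} implies Theorem~\ref{thm:main}.

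\subsection{Absorbers for two Hamilton cycles}
Our main tool completes two linear forests with linearly many paths to two Hamilton cycles, and uses up all of its own edges in doing so.

\begin{definition}
Let $I\subseteq V(H)$ have even size, possibly zero. A \emph{pairing} of $I$ is a perfect matching on $I$ made of new edges. A spanning subgraph $A\subseteq H$ is an \emph{$I$-absorber} if, for any two pairings $\sigma_1,\sigma_2$ of $I$, the edges of $A$ can be partitioned into $A_1,A_2$ so that $A_1\cup\sigma_1$ and $A_2\cup\sigma_2$ are Hamilton cycles on $V(H)$.
\end{definition}

An $I$-absorber has degree $2$ on $I$ and degree $4$ elsewhere.

\begin{theorem}\label{thm:abs}
For every $\gamma>0$ there are $\eps>0$ and $d_0$ with the following property. Let $H$ be a $(d,\gamma,\eps)$-expander with $d\ge d_0$, and let $I$ be a set of even size in which every vertex of $H$ has at most $\eps d$ neighbours. Then $H$ contains an $I$-absorber. In particular, $H$ is Hamiltonian.
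\end{theorem}

Sorting networks, as used in~\cite{HMMP,DMMPS,Muy}, rearrange paths by switches built from cycles. A graph of bounded degree may have logarithmic girth, so such networks handle only $o(n)$ paths. Our exact decomposition step, which rests on K\"onig's theorem, leaves linearly many paths in each forest.

We bridge this gap in rounds. Each round shuffles the ends of the paths through long alternating paths, called wires, and then joins a small proportion of the ends. The local lemma gives a state of the wires for which no cycle forms in either colour. The wires are not closed cycles. A small network, similar to a superconcentrator~\cite{Pip}, lets us switch them independently, and it creates fewer new ends than the round removes. Once $n^{1/3}$ ends remain, we finish with a two-colour version of the comparators in~\cite{HMMP,Muy}. No earlier Hamiltonicity theorem is used.

\subsection{Paper organization}
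Section~\ref{sec:pre} collects tools. In Section~\ref{sec:hit} we deduce Theorem~\ref{thm:hit} from Theorems~\ref{thm:dec} and~\ref{thm:abs}. We prove Theorem~\ref{thm:abs} in Section~\ref{sec:abs} and Theorem~\ref{thm:dec} in Section~\ref{sec:dec}. Section~\ref{sec:con} contains remarks and open problems.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
We write $e(S,T)$ for the number of adjacent pairs in $S\times T$, and $d(v,T)$ for the number of neighbours of $v$ in $T$. An \emph{$f$-factor} is a spanning subgraph in which each vertex $v$ has degree $f(v)$. In an \emph{equipartition} the sizes of the parts differ by at most one. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$, and hierarchies are read from right to left. We always assume $\gamma\le1$.

\subsection{Edge expansion and factors}
\begin{proposition}\label{prop:basic}\leavevmode
\begin{enumerate}[\rm(a)]
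\item If $H$ is a graph and $H^*$ is an $h$-edge-expander, then so is $H$.
\item Delete vertices and edges from an $h$-edge-expander so that each remaining vertex loses at most $a$ edges. The result is an $(h-a)$-edge-expander.
\item Add vertices to an $h$-edge-expander so that each new vertex has at least $h$ old neighbours and each old vertex has at most $h/2$ new neighbours. The result is an $h/2$-edge-expander.
\item If the common vertices of two $h$-edge-expanders form at least a $\theta$-fraction of each, then their union is a $\theta h/4$-edge-expander.
\end{enumerate}
\end{proposition}
\begin{proof}
Parts (a) and (b) are immediate. In (c), we may assume that the set $U_0$ of old vertices in $U$ contains at most half of the old vertices. Then at least $h|U_0|+h|U\sm U_0|-h|U_0|/2$ edges leave $U$. In (d), assume that $U$ contains at most half of the common vertices. One of the two graphs contains a part $U'$ of $U$ with $|U'|\ge|U|/2$, and at least $\theta|U'|/2$ vertices outside $U$.
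\end{proof}

\begin{lemma}\label{lem:flow}
Let $B$ be bipartite, let $w\colon E(B)\to[0,1]$, and write $w(v)$ for the total weight at $v$. Let $f\colon V(B)\to\mathbb Z$ have equal sums on the two sides. Suppose that $B_0\subseteq B$ is an $h$-edge-expander on whose edges $a\le w\le1-a$. If $|f(v)-w(v)|\le ah$ on $V(B_0)$ and $f(v)=w(v)$ elsewhere, then $B$ has an $f$-factor.
\end{lemma}
\begin{proof}
Let $b=f-w$ on one side of $B_0$ and $b=w-f$ on the other. Then $b$ sums to zero, so $|\sum_Ub|\le a\,e_{B_0}(U,U^c)$ for all $U$. By the max-flow min-cut theorem, $B_0$ has a flow with net outflows $b$ and at most $a$ units on each edge. Adding it to $w$ gives a fractional $f$-factor. As $B$ is bipartite, there is also an integral one.
\end{proof}

\begin{lemma}\label{lem:orient}
Let $H$ be an $h$-edge-expander. Let $b\colon V(H)\to\mathbb Z$ sum to zero and satisfy $|b|\le h$ and $b\equiv d_H\pmod2$. Then $H$ has an orientation in which outdegree minus indegree equals $b$.
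\end{lemma}
\begin{proof}
Put $f=(d_H+b)/2$. Hakimi~\cite{Hak} showed that an orientation with outdegrees $f$ exists if $\sum_Uf\ge e(H[U])$ for all $U$, with equality for $U=V(H)$. Here the difference of the two sides is $(e(U,U^c)+\sum_Ub)/2\ge0$.
\end{proof}

\subsection{Random subgraphs and partitions}
We use the following form of the Lov\'asz local lemma~\cite{AS}.

\begin{lemma}\label{lem:lll}
Let $\Delta\ge4$. Consider finitely many events determined by independent variables, each event having a positive integer weight. Suppose that an event of weight $u$ depends on at most $\Delta u$ variables and has probability at most $\Delta^{-4u}$. Suppose also that each variable affects at most $\Delta^u$ events of weight $u$. Then with positive probability no event occurs.
\end{lemma}
\begin{proof}
Give an event $E$ of weight $u$ the value $x_E=\Delta^{-3u}$. The values of the events sharing a variable with $E$ sum to at most $\Delta u\sum_{j\ge1}\Delta^{-2j}\le u/2$. Hence $x_E\prod_{E'\sim E}(1-x_{E'})\ge\Delta^{-3u}e^{-u}\ge\P(E)$.
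\end{proof}

The idea of applying the local lemma only to connected sets is taken from~\cite{FM,BL}.

\begin{lemma}\label{lem:edges}
Let $1/d\ll\eta,1/s$, and let $H$ be a graph with $\Delta(H)\le2d$. Form digraphs $H_1,\dots,H_s$ by deciding at random, independently for each edge $uv$ of $H$, which of the arcs $uv,vu$ belong to which $H_i$. With positive probability, for all $i$, every degree of $H_i^*$ is within $\eta d$ of its mean, and the number of edges leaving any $U\subseteq V(H_i^*)$ is within $\eta d|U|$ of its mean.
\end{lemma}
\begin{proof}
The number of edges leaving $S^+\cup T^-$ is the sum of its degrees minus $2e_{H_i}(S,T)$. So it suffices to control the degrees within $\eta d/3$ and each $e_{H_i}(S,T)$ within $\eta d|S\cup T|/3$. The last quantity is additive over the components of $H[S\cup T]$, so we may assume that $S\cup T$ is connected. For each connected set of size $u$, take one event of weight $u$ saying that one of its at most $4^us$ conditions fails. For $u=1$ these are the degree conditions. By Hoeffding's inequality the event has probability $e^{-\Omega(\eta^2du)}$. A vertex lies in at most $(2ed)^u$ connected sets of size $u$, so Lemma~\ref{lem:lll} applies with $\Delta=d^4$.
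\end{proof}

In particular, if $H_i^*$ is a random subgraph of an $h$-edge-expander and contains each edge with probability at least $p$, then we may take it to be a $(ph-\eta d)$-edge-expander.

Let $H$ be a $(d,\gamma,\eps)$-expander on $N$ vertices. A pair $(A,B)$ of vertex sets, not necessarily disjoint, is \emph{$g$-cut-dense} if for all $S\subseteq A$ and $T\subseteq B$,
\begin{equation}\label{eq:dense}
e(S,B\sm T)+e(A\sm S,T)\ge\frac{gd}N\big(|S||B\sm T|+|A\sm S||T|\big).
\end{equation}
Write $\sigma=|S|/|A|$ and $\tau=|T|/|B|$. We have $\sigma+\tau-2\sigma\tau\ge\frac12\min\{\sigma+\tau,2-\sigma-\tau\}$. Hence \eqref{eq:dense} implies that
\begin{equation}\label{eq:pair}
H^*[A^+\cup B^-]\text{ is a }\frac{gd}{2N}\min\{|A|,|B|\}\text{-edge-expander}.
\end{equation}
The next lemma is a bounded-degree counterpart of the subsampling lemma in~\cite{Muy}. Its proof replaces a set by a small random sample, as in property testing~\cite{GGR}.

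\begin{lemma}\label{lem:cells}
Let $1/d\ll\eta,1/k,\gamma$ and $\eps\ll\gamma$. Let $\mathcal F$ be a family of subsets of $V$ of size at most $2d$, with each element in at most $4d$ of them. Then $V$ has an equipartition into $k$ \emph{cells} such that each $F\in\mathcal F$ has $|F|/k\pm\eta d$ elements in each cell. Given a $(d,\gamma,\eps)$-expander $H$ on $V$, we may also require that any two unions of cells form a $\gamma/25$-cut-dense pair.
\end{lemma}
\begin{proof}
Choose an integer $K$ with $1/K\ll\gamma$. We may assume that $\eta\ll1/k,1/K$. Split $V$ into blocks of size $k$ and at most one smaller block. Independently for each block, send its elements to distinct cells at random. Each $F\in\mathcal F$ gives a bad event of weight $1$. For $T\subseteq V$ and $j\in[K]$, we also ask that
\begin{equation}\label{eq:levels}
N_j(T)=\{v:d(v,T)\ge j\}\text{ has }|N_j(T)|/k\pm\eta d|T|\text{ elements in each cell}.
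\end{equation}
By additivity, it suffices to impose this when $T$ is connected in the square of $H$. Give its failure weight $|T|$. Hoeffding's inequality bounds the probability by $e^{-\Omega(\eta^2d|T|)}$, and Lemma~\ref{lem:lll} applies with $\Delta=d^4$. Note that \eqref{eq:levels} with $|T|=1$ controls the degrees into cells.

Let each of $A,B$ be a cell or $V$. Put $N=|V|$ and $D=d|B|/N$, and let $\kappa(S,T)$ be the left side of \eqref{eq:dense} divided by $D|A|$. The minimum of $\kappa(S,T)$ over $S$ is
\[
\phi_{A,B}(T)=\frac1{D|A|}\sum_{v\in A}\min\{d(v,T),d(v,B\sm T)\}.
\]
We claim that
\begin{equation}\label{eq:phi}
|\phi_{A,B}(T)-\phi_{V,B}(T)|\le\gamma\tau/100.
\end{equation}
Put $x_v=d(v,T)/D$ and $\chi(x)=\max\{0,\min\{x,1-x\}\}$. The summand above is $D(\chi(x_v)\pm O(\eps x_v))$. Form $T'\subseteq T$ by keeping each element with probability $K/D$. Then $X_v=d(v,T')/K$ has mean $x_v$ and variance at most $x_v/K$. It follows that
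\[
|\E\chi(X_v)-\chi(x_v)|\le8x_v/\sqrt K.
\]
Indeed, for $x_v\ge1/4$ we use that $\chi$ is $1$-Lipschitz, and for $x_v<1/4$ we use $0\le X_v-\chi(X_v)\le8(X_v-x_v)^2$. The function $v\mapsto\chi(X_v)$ is a combination of the indicators of the sets $N_j(T')$, with coefficients at most $1/K$ in absolute value. By \eqref{eq:levels}, its averages over $A$ and over $V$ differ by $O(\eta kd|T'|/N)$, which has mean $O(\eta kK\tau)$. The averages of $x_v$ over $A$ and over $V$ are at most $2\tau$. This proves \eqref{eq:phi}.

If $(A,B)$ is $g$-cut-dense, then $\phi_{A,B}(T)\ge g\tau$ whenever $\tau\le1/2$. Conversely, for $g\le1$ this bound makes the pair $g/4$-cut-dense. To see this, take complements so that $\tau\le1/2$. If $\sigma\le2\tau$, then $\kappa\ge g(\sigma+\tau)/3$. Otherwise the degrees give $\kappa\ge(1-2\eps)\sigma-(1+2\eps)\tau\ge(\sigma+\tau)/4$.

Now $(V,V)$ is $\gamma$-cut-dense. By \eqref{eq:phi}, $(B,V)$ is $\gamma/5$-cut-dense for each cell $B$, and so is $(V,B)$ by symmetry. By \eqref{eq:phi} again, $(A,B)$ is $\gamma/25$-cut-dense for all cells $A,B$, equal or not. Both sides of \eqref{eq:dense} are additive over pairs of cells, which finishes the proof.
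\end{proof}

\section{Hitting time properties}\label{sec:hit}
In this section we prove Theorem~\ref{thm:hit}, assuming Theorems~\ref{thm:dec} and~\ref{thm:abs}. After halving $\gamma$, we may assume that $G$ is a $(d,\gamma,0)$-expander. Fix $1/d_0\ll\eps\ll c\ll\gamma$, let $n\to\infty$, and put $m=\min\{d,\log n\}$.

\subsection{The structure of the process}
\begin{lemma}\label{lem:process}
Whp the following holds for every $t<e(G)$ with $\delta(G_t)\ge1$. Put $H=G_t$, $D=2t/n$ and $y=D-\delta(H)$. Then $D\ge m/2$, $y\ge1/2$, and there is a set $Z\subseteq V(H)$ such that:
\begin{enumerate}[label=\rm(P\arabic*)]
\item\label{P1} $\Delta(H)\le D+800y$, and the vertices outside $Z$ have degree $D\pm\eps y$. If $y<1/\eps$, they have degree $d$.
\item\label{P2} Every vertex has at most $\eps D$ neighbours in $Z$.
\item\label{P3} $H-Z$ is a $(D,\gamma/5,2\eps)$-expander.
\item\label{P4} If $\delta(H)<D/4$, then any two vertices of degree at most $D/10^5$ are at distance at least $5$.
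\end{enumerate}
\end{lemma}
\begin{proof}
Generate the process by independent uniform edge labels in $[0,1]$, and let $G(p)$ consist of the edges with label at most $p$. For $p=t/e(G)=D/d$, the graph $G(p)$ has exactly $t$ edges with probability at least $n^{-2}$. So a property failing in each such $G(p)$ with probability $o(n^{-4})$ holds whp at all times. We also use Finner's inequality~\cite{Fin}: if each of a set of independent variables affects at most two of the events $E_i$, then $\P(\bigcap E_i)\le\prod\P(E_i)^{1/2}$.

Define $p_0$ by $(1-p_0)^d=n^{-0.9}$, so that $m/2\le dp_0\le m$. For $p\le p_0$, the probability that $G(p)$ has no isolated vertex is at most $(1-n^{-0.9})^{n/2}$. Thus we may assume $p_0\le p<1$.

\emph{Degrees.} Let $X\sim\Bin(d,p)$ and
\[
J(x)=x\log\frac xD+(d-x)\log\frac{d-x}{d-D}.
\]
The tail of $X$ beyond $x$ has probability at most $e^{-J(x)}$, and $\P(X=j)\ge e^{-J(j)}/\sqrt{2d}$. Put $\mu=\min\{D,d-D\}$ and $\psi(z)=z\log(1+z/\mu)$. For $x\ge-1$, the function $(1+x)\log(1+x)-x$ lies between $\frac12|x|\log(1+|x|)$ and $\frac32|x|\log(1+|x|)$. This gives
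\[
\psi(|x-D|)/2\le J(x)\le3\psi(|x-D|).
\]
Also $K\psi(z)\le\psi(Kz)\le K^2\psi(z)$ for $K\ge1$. Define $y_0$ by $\psi(y_0)=(\log n)/10$. Since $J(0)\ge0.9\log n$, we have $y_0\le D$.

If $y_0\ge2$, then $\P(X=\lceil D-y_0\rceil)\ge n^{-0.9}$, and by Finner's inequality we may assume $y\ge y_0/2$. If $y_0<4/\eps$, then $\mu=o(1)$ and so $D=d-o(1)$. As $\delta(H)\le d-1$, this gives $y\ge1/2$. In all cases $y\ge\max\{y_0/4,1/2\}$.

Let $Z$ be the set of vertices whose degree differs from $D$ by more than $\eps y_0/8$. Since $\P(X\ge D+200y_0)\le n^{-10}$, we obtain \ref{P1}.

A given vertex $u$ lies in $Z$ with probability $\pi\le2n^{-\eps^2/1280}$. Conditional on the presence of a given edge at $u$, this probability is at most $\sqrt{\pi\E X^2}/D\le2\sqrt\pi$, by symmetry and Cauchy--Schwarz. Let $j=\lceil\eps D\rceil$. By Finner's inequality, a given vertex has at least $j$ neighbours in $Z$ with probability at most
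\[
\binom djp^j(2\sqrt\pi)^{j/2}\le(e/\eps)^j(2\sqrt\pi)^{j/2}\le n^{-10}.
\]
This proves \ref{P2}.

\emph{Expansion.} We have $\P(\Bin(M,p)\le Mp/2)\le(1-p)^{M/24}$. For $p\le15/16$ this follows from the bound $e^{-Mp/8}$, and otherwise from the bound $2^M(1-p)^{M/2}$. For $U\subseteq V(G^*)$ with $|U|\le n$, the edges leaving $U$ come from at least $\gamma d|U|/2$ edges of $G$. Call $U$ bad if fewer than $\gamma D|U|/4$ of these are present. Note that $(1-p)^{2d}\le e^{-D}n^{-0.9}$.

Consider the bad sets whose projection to $V(G)$ is connected in $G(p)$ and has size $u\ge1000/\gamma$. Choosing a spanning tree of the projection and using Harris' inequality, we bound their expected number by
\[
\sum_{u\ge1000/\gamma}n(3eD)^u\big(e^{-D}n^{-0.9}\big)^{\gamma u/96}\le n^{-8}.
\]
It suffices to check \ref{P3} for connected sets in $(H-Z)^*$. For those with more than $2000/\gamma$ vertices, use the above and \ref{P2}. For the others, use the minimum degree.

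\emph{Small degrees.} By Chernoff's bound we may assume $\delta(H)\ge D/4$ whenever $D\ge100\log n$. At the remaining times $D\le100m$, and whp $G(p_0)\subseteq H\subseteq G(p_1)$ at all of them, where $p_1=\min\{1,200\log n/d\}$. The first inclusion holds because $G(p_0)$ has an isolated vertex. Moreover,
\[
\P\big(\Bin(d-1,p_0)\le m/1000\big)\le(1000e)^{m/1000}(1-p_0)^{0.998d}\le n^{-0.8}.
\]
Consider paths of length between $1$ and $4$ in $G(p_1)$ whose ends both have degree at most $m/1000$ in $G(p_0)$. By Harris' inequality, their expected number is $O(n\log^4n\cdot n^{-1.6})=o(1)$. This proves \ref{P4}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hit}}
The final graph $G$ is covered by Theorem~\ref{thm:dec}. So let $H$ be as in Lemma~\ref{lem:process}, and put $\delta=\delta(H)$ and $V=V(H)$.

\medskip\noindent\textbf{Case 1: $\delta\le cD$.}
Let $Z_0\subseteq Z$ be the set of vertices of degree at most $D/10^5$. Use Lemma~\ref{lem:edges} to keep each edge of $H-Z$ with probability $10^{-6}$. For each vertex of $Z\sm Z_0$, add $\lceil10^{-6}D\rceil$ of its edges to $V\sm Z$. By Proposition~\ref{prop:basic}(c), this gives a $(10^{-6}D,\gamma/20,O(\eps))$-expander $H_0$ on $V\sm Z_0$. Theorem~\ref{thm:abs} still applies to $H_0$ after deleting any subgraph of maximum degree $cD$.

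We remove $\lfloor\delta/2\rfloor$ Hamilton cycles one at a time. At each step, choose two unused edges at each $z\in Z_0$. Let $I$ be the set of their other ends, paired through $Z_0$. By \ref{P4}, these ends are distinct and outside $Z_0$, and every vertex has at most two neighbours in $I$. An $I$-absorber in the unused part of $H_0$ gives the next cycle. If $\delta$ is odd, finally match each $z\in Z_0$ along an unused edge. The unmatched vertices span a Hamilton cycle of unused edges of $H_0$, from which we complete the matching.

\medskip\noindent\textbf{Case 2: $\delta>cD$.}
Let $f=\delta$ on $V$, except that if $n\delta$ is odd we put $f(v_0)=\delta-1$ at one vertex $v_0$ of minimum degree. Note that $v_0\in Z$. We find an $f$-factor by deleting an $x$-factor, where $x=d_H-f$. The function $x$ has even sum.

Suppose first that $y<1/\eps$. By \ref{P1}, $x$ takes its maximum value $d-\delta$ on all of $V\sm Z$. If this value is odd, the vertices with odd $x$ induce a $(D,\gamma/10,3\eps)$-expander of even order. It has a perfect matching by Theorem~\ref{thm:abs}. In that case delete this matching from $H$ and update $x$. Then redefine $y$ as the common, even, value of $x$ on $V\sm Z$.

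In all cases we can now write $x=x^++x^-$, where $x^+$ and $x^-$ are non-negative integer functions with equal sums. They are $O(y)$ everywhere and $(1\pm2\eps)y/2$ outside $Z$. Use Lemma~\ref{lem:edges} to put each edge of $H-Z$ into a graph $F_0$ with probability $c/4$, and otherwise into a digraph $B_0$ with a random direction. Then $F_0^*$ is a $c\gamma D/30$-edge-expander, and $B_0^*$ is a $\gamma D/20$-edge-expander with degrees $(1\pm O(\eps))(1-c/4)D/2$. Give each arc of $B_0$ the weight $y/((1-c/4)D)$. As $y\le(1-c)D$, this lies in $[a,1-a]$ for $a=cy/(2D)$.

Each $v\in Z$ has at least $x(v)+cD/2$ edges to $V\sm Z$. Direct at least $x^+(v)+cD/5$ of them outwards and at least $x^-(v)+cD/5$ inwards. Spread the weights $x^+(v)$ and $x^-(v)$ evenly over these two groups. By \ref{P2}, all weighted degrees outside $Z$ differ from $x^\pm$ by $O(\eps y/c)\le a\gamma D/20$. Lemma~\ref{lem:flow} gives an $x$-factor avoiding $F_0$.

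Its complement $F$ is an $f$-factor containing $F_0$. By Proposition~\ref{prop:basic}(c), $F^*$ is a $c\gamma D/60$-edge-expander. If $n\delta$ is odd, take a Hamilton cycle of $F$ and delete its matching that misses only $v_0$. The remaining graph is regular, and Theorem~\ref{thm:dec} completes an optimal packing.\qed

\section{Absorbers in expanders}\label{sec:abs}
In this section we prove Theorem~\ref{thm:abs}. Choose
\[
1/d\ll\eps\ll1/k\ll\theta\ll\nu\ll\zeta\ll\rho\ll\gamma,
\]
with $\theta k$ an integer. Implicit constants may depend on $\nu,\zeta,\rho,\gamma$, but not on $\theta$ or $k$. Put $g=\gamma/50$, and let $t$ be the least odd positive integer with $(1-g/4)^t\le10^{-4}$. Let $N=|V(H)\sm I|$. Double counting gives $|I|\le2\eps N$.

Apply Lemma~\ref{lem:cells} to $H-I$, taking for $\mathcal F$ the neighbourhoods outside $I$ of all vertices of $H$. We obtain $k$ cells such that any two unions of cells are $g$-cut-dense. Moreover, every vertex of $H$ has $(1\pm3\eps)d|X|/N$ neighbours in each union of cells $X$. Choose disjoint unions of cells whose sizes, up to rounding to whole cells, are
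\[
|Z_i|=(1-g/4)^i\rho^2N,\qquad|Y_i|=(1-g/4)^i\rho^3N\quad(0\le i\le t),\qquad|R|=|R_0|=\rho^4N.
\]
Group as many as possible of the other cells into sets $C_0,\dots,C_b$ of $\theta k$ cells each. Remove at most one vertex per cell to make these sets equal in size. Let $\Omega$ be the set of vertices outside $I\cup C_0\cup\dots\cup C_b$. It consists of at most $\rho k$ cells and at most $k$ further vertices. Put $I'=I\cup C_0\cup C_b$, so that $|I'|\le3\theta N$. Most of the work goes into the following lemma.

\begin{lemma}\label{lem:core}
There are a subgraph $A\subseteq H$ and sets $I'\subseteq V_1,V_2\subseteq I'\cup\Omega$ with the following property. For any pairings $\sigma_1,\sigma_2$ of $I'$, the edges of $A$ split into $A_1,A_2$ so that each $A_c\cup\sigma_c$ is a cycle with vertex set $V_c$.
\end{lemma}

\subsection{Embedding trees and links}
We adapt the method of Friedman and Pippenger~\cite{FP}, with the removal of leaves as in~\cite{FFP,DKN}. Small sets in $H$ may expand only slightly. Our trees therefore branch only after passing through a sequence of slowly shrinking layers.

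Vertices own \emph{slots}, each pointing to a layer, as follows.
\begin{itemize}
\item For $i<t$, a vertex of $Y_i$ owns one slot pointing to $Y_{i+1}$, and a vertex of $Z_i$ owns one pointing to $Z_{i+1}$.
\item A vertex of $Y_t\cup R_0$ owns two slots pointing to $Y_0$.
\item A vertex of $Z_t\cup I'\cup R\cup R_0\cup Y_0\cup\dots\cup Y_t$ owns two slots pointing to $Z_0$.
\end{itemize}
For a slot $s$, let $\Gamma(s)$ be the set of neighbours of its owner in the layer to which it points. Put $m=\lfloor\rho^4N\rfloor$. Every set $U$ of at most $2m$ slots satisfies
\begin{equation}\label{eq:hall}
|\Gamma(U)|\ge(1+g/3)|U|.
\end{equation}
It is enough to check this for slots pointing to one layer. If the layer is $Y_0$ or $Z_0$, then all owners of such slots together are fewer than a thousandth of the layer, and double counting edges gives $|\Gamma(U)|\ge2|U|$. Otherwise, let $\sigma\le1/4$ and $\tau$ be the proportions of their layers taken by the owners of $U$ and by $\Gamma(U)$. If $\tau\le1/2$, then \eqref{eq:dense} gives $g\tau\le(1+3\eps)\tau-(1-3\eps)\sigma$. So in any case $\tau\ge(1+g)\sigma$, which implies \eqref{eq:hall}.

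To \emph{fill} a free slot $s$ is to assign to it an unassigned vertex of $\Gamma(s)$. For a set $U$ of free slots, let $\partial(U)$ be the number of unassigned vertices in $\Gamma(U)$ minus $|U|$. An assignment is \emph{good} if $\partial(U)\ge0$ whenever $|U|\le2m$. The empty assignment is good.

\begin{lemma}\label{lem:fp}
In a good assignment with at most $gm/3$ filled slots, any free slot can be filled so that the assignment stays good. Freeing a filled slot always keeps an assignment good.
\end{lemma}
\begin{proof}
Call $U$ tight if $|U|\le2m$ and $\partial(U)=0$. By \eqref{eq:hall}, tight sets have size at most $m$. Since $\partial$ is submodular, they are closed under union. Given a free slot $s$, let $U$ be the union of the tight sets not containing $s$. As $\partial(U\cup\{s\})\ge0$, there is an unassigned vertex in $\Gamma(s)\sm\Gamma(U)$. Assigning it to $s$ keeps the assignment good. When a slot is freed, every set containing it gains the released vertex, which proves the second claim.
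\end{proof}

A \emph{$Y$-step} is a path obtained by filling a slot pointing to $Y_0$ and continuing through $Y_1,\dots,Y_t$. A \emph{$Z$-step} is defined in the same way. Steps have the even length $t+1\ge4$. By a \emph{tree} we mean a complete binary tree with its edges replaced by steps. The vertices of the original binary tree are its \emph{principal} vertices.

Apart from temporary trees with at most $10^4t\zeta N$ vertices in total, we shall use at most $\nu N$ vertices of $\Omega$. We verify this in Section~\ref{sec:close}. Lemma~\ref{lem:fp} therefore lets us grow and withdraw steps and trees freely. Fix also a matching $\mathcal M$ of at least $|R_0|/5$ edges in the nearly regular graph $H[R_0]$.

\begin{lemma}\label{lem:conn}
There is an odd integer $j_0\ge3$, depending only on $\zeta,\rho,\gamma$, with the following property. Call a path a \emph{connector} if it has length $j_0$ and its inner vertices are unused vertices of $R$. Any disjoint sets $S,T\subseteq Y_t\cup Z_t$ of size at least $\zeta N$ are joined by at least $\nu N(2d)^{j_0}$ connectors.
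\end{lemma}
\begin{proof}
By double counting, the set $S'$ of vertices of $R$ with at least $\zeta d/4$ neighbours in $S$ has size at least $\zeta|R|/8$. Define $T'$ likewise. Apply Cheeger's inequality~\cite{Chung} to $H[R]^*$, using \eqref{eq:pair}. It shows that the non-trivial eigenvalues of the random walk on $H[R]$ have absolute value at most $1-g^2/50$. Hence, for a large odd constant $j_0$, a stationary walk of length $j_0-2$ starts in $S'$ and ends in $T'$ with probability at least $\zeta^2/200$. This gives at least $\beta N(2d)^{j_0}$ walks of length $j_0$ from $S$ to $T$ through $R$, where $\beta=\beta(\zeta,\rho,\gamma)>0$. Of these, $O(Nd^{j_0-1})$ repeat a vertex, and at most $j_0\nu N(2d)^{j_0}$ meet a used vertex of $R$.
\end{proof}

\begin{lemma}\label{lem:link}
Take two disjoint sets of $j\le3\theta N$ vertices each, all lying in $I'$ or already used, and all having a free slot pointing to $Z_0$. The two sets can be joined by $j$ disjoint paths whose inner vertices are new and number $O(j\log(N/j))$ in total.
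\end{lemma}
\begin{proof}
Suppose that $i$ vertices remain in each set. From each, grow a $Z$-step followed by a tree, so that each side has between $\zeta N$ and $2\zeta N$ leaves. Join a leaf on one side to a leaf on the other by a connector, and withdraw everything outside the resulting path. The path has length $O(\log(N/i))$. Now sum over $i\le j$.
\end{proof}

We call these paths \emph{links}. We cannot choose which vertices get linked, except by taking $j=1$. Every link will have a fixed colour $c\in\{1,2\}$. Every vertex will be an end of at most one link of each colour, so the required slots are always free.

\subsection{Independent wires}
A \emph{wire} is a path $u_1v_1u_2v_2\dots u_Lv_L$. Its two \emph{states} are its two alternating colourings with colours $1$ and $2$.

\begin{lemma}\label{lem:wires}
Let $w\le3\theta N$ and $L$ be positive integers. Using $O(wL+w\log(N/w))$ new vertices, we can build a graph $K$ inside $R\cup R_0\cup Y_0\cup\dots\cup Y_t$ that contains $w$ disjoint wires and has the following properties.
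\begin{enumerate}[label=\rm(K\arabic*)]
\item\label{K1} $\Delta(K)\le3$, and the vertices of wires have degree $2$. Every neighbour of a vertex of degree $3$ has degree at most $2$ and lies on no wire.
\item\label{K2} Only $O(w\log(N/w))$ vertices of $K$ lie outside the wires.
\item\label{K3} Every choice of states for the wires extends to a $2$-colouring of $E(K)$ in which colour $1$ is a perfect matching.
\end{enumerate}
\end{lemma}
\begin{proof}
We build $2w$ \emph{long nodes} and $2w$ \emph{short nodes}. For each, take an unused edge $xx'\in\mathcal M$ and grow a $Y$-step from each end. For a long node, extend the step at $x$ by $\lceil2L/(t+1)\rceil$ further steps, and let the first $2L$ vertices from $x$ in this direction be its wire. This gives a \emph{central path} of odd length. At its two ends grow an \emph{in-tree} and an \emph{out-tree}, each with $2^h$ leaves, where $20\zeta N\le w2^h<40\zeta N$.

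We add connectors from leaves of out-trees to leaves of in-trees, using each leaf at most once. They define a digraph on the nodes, with loops allowed. Consider the at most $2^{8w}$ ordered pairs of sets of at least $w/10$ nodes, not necessarily disjoint. We want an arc from the first set of each pair to the second. While only $O(w)$ leaves are used, each such set has at least $\zeta N$ unused leaves of either kind. There are at most $N(2d)^{j_0}$ connectors starting at leaves. By Lemma~\ref{lem:conn} and averaging, one of them serves a $\nu$-fraction of the pairs not yet served. So $O(w)$ connectors serve all pairs. Withdraw all steps of the trees that do not lead to a used leaf. Then $O(w\log(N/w))$ vertices remain outside the wires.

Next, repeatedly discard a set $U$ of fewer than $w/10$ nodes having fewer than $|U|$ outneighbours, or fewer than $|U|$ inneighbours, among the remaining short nodes. Suppose that the union of the discarded sets of one type reaches size $w/10$, and consider the first such moment. Fewer than $3w/10$ nodes have been discarded, and this union has fewer than $w/5$ neighbours of the relevant kind among the remaining short nodes. So it misses at least $w$ short nodes, a contradiction. Hence the procedure discards fewer than $w/5$ nodes. Let $K$ consist of the remaining short nodes, any $w$ of the remaining long nodes, and the connectors between them. Properties \ref{K1} and \ref{K2} hold.

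Let $X$ consist of all short nodes of $K$ and an arbitrary set of its long nodes. We claim that $X$ is spanned by disjoint directed cycles. Otherwise Hall's theorem gives $U,U'\subseteq X$ with $|U|+|U'|>|X|$ and no arc from $U$ to $U'$. One of them, say $U$, has size less than $w/10$. Then $U$ has at least $|U|$ outneighbours in $X$, a contradiction.

Take the perfect matching of each connector on these cycles, and of the central path of each node outside $X$. In all other connectors and central paths, take the perfect matching of the interior. This covers exactly one principal vertex of each pruned tree. Since steps have even length, the rest of the tree has a perfect matching. We obtain a perfect matching of $K$ in which a wire is in one state if its node lies in $X$ and in the other state if not. This proves \ref{K3}.
\end{proof}

\subsection{Reducing the number of paths}
\begin{definition}
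A \emph{partial absorber of width $M$} is a subgraph $A$ together with sets $O_c\subseteq V_c$ for $c=1,2$, where $|O_c|=M$, such that the following holds. For any pairings $\sigma_1,\sigma_2$ of $I'$, the edges of $A$ split into $A_1,A_2$ so that $A_c\cup\sigma_c$ is a linear forest on $V_c$, with no isolated vertices and with set of ends $O_c$. The vertices of $O_c$ are the \emph{$c$-ports}.
\end{definition}

The empty graph on $I'$ is a partial absorber of width $|I'|$.

\begin{lemma}\label{lem:round}
Let $N^{1/3}<M\le3\theta N$ and $\ell=\lceil\log_2(N/M)\rceil$. A partial absorber of width $M$ can be extended, using $O(M\ell^2)$ new vertices, to one of positive width at most $(1-1/(12\ell^3))M$.
\end{lemma}
\begin{proof}
Since $\theta\ll\nu$, the number $\ell$ is large compared with all implicit constants. Let $q$ be least with $Q:=2^q-1\ge\ell^3$, and put
\[
L=2\ell^2Q,\qquad a=\lfloor M/L^q\rfloor,\qquad w=qaL^{q-1}.
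\]
Here $Q\le3\ell^3$, $q=O(\log\ell)$ and $L^q\le2^{\ell/4}\le M/2$. Thus $M/2\le aL^q\le M$, and both $\log(N/a)$ and $\log(N/w)$ are $O(\ell)$. Take $K$ from Lemma~\ref{lem:wires}. The number of its vertices outside wires is
\begin{equation}\label{eq:loss}
O(w\ell)=O\big(qM/(\ell Q)\big)\le M/(4Q).
\end{equation}

\emph{Construction.} For each $i\in[q]$ and each line of $\mathbb Z_L^q$ in the $i$th coordinate direction, take $a$ wires. These wires form \emph{level} $i$. On such a wire, label $u_j$ and $v_j$ by the point of the line whose $i$th coordinate is $j$. Call $u_j$ an \emph{input} and $v_j$ an \emph{output}. Every label appears on $a$ inputs and $a$ outputs of each level. An output of level $q$ is a \emph{target} if its label $x$ satisfies
\[
x_1+2x_2+\dots+2^{q-1}x_q\equiv0\pmod Q.
\]
There are $aL^q/Q$ targets, an even number.

Do the following for each colour $c$, using links of colour $c$. Select $aL^q$ of the $c$-ports, give each label to $a$ of them, and regard them as the outputs of level $0$. For each $i\in[q]$ and each label, link the outputs of level $i-1$ with that label to the inputs of level $i$ with that label. Finally, link one half of the targets to the other half. By Lemmas~\ref{lem:link} and~\ref{lem:wires}, we have used $O(qM\ell)=O(M\ell^2)$ vertices.

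In all colourings from \ref{K3}, the degree of each vertex in each colour is the same. The new $c$-ports are the unselected old $c$-ports, the outputs of level $q$ other than targets, and the vertices of $K$ outside wires that have degree $1$ in colour $c$. By \eqref{eq:loss}, their number is at most $M-M/(2Q)+M/(4Q)$, and it is positive.

\emph{Choosing the states.} Fix $\sigma_1,\sigma_2$ and a suitable colouring of the old partial absorber. Call two old $c$-ports \emph{mates} if they are the ends of one path of colour $c$. We must choose the states so that neither colour contains a cycle.

For a selected $c$-port and $\omega\in\{0,1\}^q$, define a \emph{route} as follows. Start at the port and follow the links of colour $c$. On entering a wire of level $i$ at $u_j$, leave it at $v_{j-\omega_i}$, with indices modulo $L$. The route is \emph{active} if, for each $i$, the edges $u_jv_j$ of its wire in level $i$ have colour $c$ exactly when $\omega_i=0$. It is \emph{dangerous} if it ends at a target.

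By \ref{K1}, no monochromatic cycle contains a vertex of $K$ outside the wires. Indeed, such a vertex has degree $1$ in colour $1$, and if it has degree $2$ in colour $2$, then its neighbours have degree at most $1$ in that colour. The wire edges of colour $c$ and the links between levels form disjoint paths running monotonically through the levels. A maximal path of this kind can lie on a cycle only if it runs from a selected port to a target. From that port the cycle continues to its mate, and then along another such path. So it suffices to avoid the following bad events: \emph{two given dangerous routes, starting at mates, are both active}.

Choose the states independently and uniformly. Two active routes of one colour from different ports are vertex-disjoint. If they share a wire in level $i$, their labels differ in coordinate $i$ from then on, so they share no later wire. Hence each bad event has probability at most $2^{1-2q}$. It depends on at most $2q$ wires.

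A route starting at label $x$ ends at label $x-\omega$. The sum $\sum2^{i-1}\omega_i$ takes each value in $\{0,\dots,Q\}$ once, so each port has at most two dangerous routes. For fixed $c$ and $\omega$, exactly $L$ routes pass through a given wire, and their final labels form a line. Since $Q$ is odd, exactly $L/Q=2\ell^2$ of them are dangerous. Thus each wire affects at most $2\cdot2^q\cdot2\ell^2\cdot2$ bad events. As
\[
2^{1-2q}\cdot2q\cdot2^{q+3}\ell^2\le32q/\ell<1/4,
\]
the symmetric local lemma gives states avoiding all bad events. By \ref{K3} they extend to $K$, and then both colours are linear forests.

In particular, both numbers of ports are even. To make them equal, add unused edges of $\mathcal M$ as one-edge paths to the colour with fewer ports.
\end{proof}

\subsection{Closing the cycles}\label{sec:close}
\begin{proof}[Proof of Lemma~\ref{lem:core}]
Apply Lemma~\ref{lem:round} until the width $M$ is at most $N^{1/3}$. Each value of $\ell$ occurs in $O(\ell^3)$ rounds. So the number of vertices used is
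\[
O\Big(N\sum_{\ell\ge\log_2(1/3\theta)}\ell^52^{-\ell}\Big)\le\nu N/2.
\]

We now build a \emph{$c$-comparator}. From each end of an unused edge of $\mathcal M$, grow a $Y$-step and then a tree with between $\zeta N$ and $2\zeta N$ leaves. Join the two trees by a connector and withdraw the rest. This gives a cycle of even length $O(\log N)$. Write its vertices in cyclic order as $x,x',y,z_{-h},\dots,z_h$, and put $y'=z_0$. For each $j\in[h]$, join $z_j$ to $z_{-j}$ by a link of each colour.

Colour the cycle alternately, in either way. Each colour contains exactly one of the edges $yz_{-h}$ and $xz_h$. This edge starts a monochromatic path that alternates between links and cycle edges, covers all the $z_j$, and ends at $y'$. So in both colours the structure behaves like the alternately coloured $4$-cycle $xx'yy'$. Add a link of colour $3-c$ from $x'$ to $y'$. In either colouring, colour $3-c$ now forms a single path from $x$ to $y$. Colour $c$ joins $\{x,y\}$ to $\{x',y'\}$ by two paths, and the two colourings give the two possible bijections. The vertex set covered by each colour does not change.

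For each $c$, take $\binom M2$ such $c$-comparators. Use links of colour $c$ to arrange them as a bubble sort network whose inputs are the $c$-ports. This network can join its inputs to its outputs by any bijection. Join its outputs in pairs by links of colour $c$, except that one pair is joined by a chain of links passing through the $x$--$y$ paths of all $(3-c)$-comparators. However the $c$-ports are paired by the linear forest, some bijection turns colour $c$ into a single cycle. The choices for the two colours do not affect each other. This last stage uses $O(M^2\log^2N)\le\nu N/2$ vertices.
\end{proof}

\subsection{Covering the remaining vertices}
\begin{proof}[Proof of Theorem~\ref{thm:abs}]
Take $A,V_1,V_2$ from Lemma~\ref{lem:core}. For $c=1,2$ in turn, we find a linear forest $F_c$ of unused edges with set of ends $C_0\cup C_b$ and set of inner vertices $V(H)\sm V_c$. Given a pairing $\sigma_c$ of $I$, the paths of $F_c$ extend it to a pairing of $I'$. Thus $A\cup F_1\cup F_2$ is an $I$-absorber.

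Distribute the cells and the further vertices of $\Omega$ evenly into $b$ groups. Every vertex has at most $4\rho\theta d$ neighbours in each group. Let $E_i$ be the part of the $i$th group outside $V_c$. Form a bipartite graph with sides $C_{i-1}^+\cup E_i^+$ and $E_i^-\cup C_i^-$, using the unused edges from $C_{i-1}$ to $C_i$, from $C_{i-1}$ to $E_i$, and from $E_i$ to $C_i$. At most six edges at any vertex have been used. By \eqref{eq:pair}, the edges of the first kind form a $g\theta d/4$-edge-expander. Give them weight $1/(\theta d)$, and spread weight $1$ evenly over the edges at each vertex of $E_i^+\cup E_i^-$. All other weighted degrees are then $1\pm10\rho$. Lemma~\ref{lem:flow} gives a perfect matching. It corresponds to $|C_i|$ disjoint paths from $C_{i-1}$ to $C_i$ covering $E_i$. Concatenating these paths over $i\in[b]$ gives $F_c$.
\end{proof}

\section{Hamilton decompositions}\label{sec:dec}
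We set aside one absorber for every two Hamilton cycles. Absorbers come in groups that share their vertex set and their set $I$. We divide the remaining edges exactly among the groups, and then decompose each share into linear forests with set of ends $I$.

\subsection{Splitting with prescribed degrees}
\begin{lemma}\label{lem:split}
Let $1/d\ll1/s\le\eps\ll\gamma$, and let $G$ be a $(d,\gamma,\eps)$-expander on $V$. Let $X_1,\dots,X_s\subseteq V$ be such that each vertex lies in at most $\eps s$ of these sets and has at most $\eps d$ neighbours in each. Let $f_1,\dots,f_s$ be integer functions on $V$, each with even sum, such that $\sum_\alpha f_\alpha=d_G$. Suppose that $f_\alpha=0$ on $X_\alpha$ and $f_\alpha=(1\pm\eps)d/s$ elsewhere. Then $G$ decomposes into $f_\alpha$-factors $F_\alpha$ such that each $F_\alpha-X_\alpha$ is a $\gamma d/(8s)$-edge-expander.
\end{lemma}
\begin{proof}
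Call $\alpha$ admissible for an edge if neither end lies in $X_\alpha$. With probability $1/2$, put the edge into a graph $F'_\alpha$ for a uniformly random admissible $\alpha$. Otherwise direct it at random and put it into $R_{\alpha\beta}=R_{\beta\alpha}$ for a uniformly random pair of distinct admissible indices. By Lemma~\ref{lem:edges} and Proposition~\ref{prop:basic}, we may assume the following. On $V\sm X_\alpha$, the graph $F'_\alpha$ is a $\gamma d/(8s)$-edge-expander with degrees $(1\pm O(\eps))d/(2s)$. On the two copies of $V\sm(X_\alpha\cup X_\beta)$, the graph $R_{\alpha\beta}^*$ is a $\gamma d/(8s^2)$-edge-expander with degrees $(1\pm O(\eps))d/(2s^2)$.

We divide $R_{\alpha\beta}$ between $F_\alpha$ and $F_\beta$. Let $d_{\alpha\beta}(v)$ be the total degree of $v$ in $R_{\alpha\beta}$, and let $J_v=\{\alpha:v\notin X_\alpha\}$. The degrees $g_{\alpha\beta}(v)$ of the part given to $F_\alpha$ must satisfy, for distinct $\alpha,\beta\in J_v$,
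\begin{equation}\label{eq:share}
g_{\alpha\beta}(v)+g_{\beta\alpha}(v)=d_{\alpha\beta}(v),\qquad\sum_\beta g_{\alpha\beta}(v)=f_\alpha(v)-d_{F'_\alpha}(v).
\end{equation}
The errors $e_\alpha(v)=f_\alpha(v)-d_{F'_\alpha}(v)-\frac12\sum_\beta d_{\alpha\beta}(v)$ are $O(\eps d/s)$ and sum to zero over $J_v$. So a real solution is
\begin{equation}\label{eq:sol}
g_{\alpha\beta}(v)=\frac{d_{\alpha\beta}(v)}2+\frac{e_\alpha(v)-e_\beta(v)}{|J_v|}.
\end{equation}
To get an integer solution, fix $\alpha_0\in J_v$. Round the values for the pairs not containing $\alpha_0$, keeping the first equation, and let \eqref{eq:share} determine the others. The second equation for $\alpha_0$ follows from the rest. No value changes by more than $s$.

Call a pair $\alpha\beta$ odd if $\sum_vg_{\alpha\beta}(v)$ is odd. By \eqref{eq:share}, this notion is symmetric and the odd pairs form a graph with even degrees. That graph is a sum modulo $2$ of at most $s^2$ triangles. For each such triangle, choose a vertex outside its three sets $X_\alpha$, which is possible as $|X_\alpha|\le2\eps|V|$. At this vertex, add $1$ to the three values going around the triangle in one direction, and subtract $1$ from the three opposite values. This preserves \eqref{eq:share}, and in the end no pair is odd.

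Finally, for $\alpha<\beta$ write $g_{\alpha\beta}=g^++g^-$, where $g^+$ and $g^-$ are integer functions with equal sums and $|g^+-g^-|\le1$. They differ from half the degrees of $R_{\alpha\beta}^*$ by $O(\eps d/s^2)$. Lemma~\ref{lem:flow}, with all weights $1/2$, gives the required division.
\end{proof}

\subsection{Decomposing into linear forests}
In the next lemma we omit the isolated vertices $P^-\cup P'^+$ from the bipartite graphs.

\begin{lemma}\label{lem:forests}
For every $c>0$ there is an even integer $s$ such that the following holds for all large multiples $r$ of $s$. Let $B$ be an oriented graph on the disjoint union $P\cup W\cup P'$. Suppose that the vertices of $P$ are sources of outdegree $r$, those of $P'$ are sinks of indegree $r$, and those of $W$ have indegree and outdegree $r$. Let $T$ be the spanning subgraph formed by the arcs meeting $P\cup P'$. If $T^*$ is a $cr$-edge-expander, then $B$ decomposes into $r$ spanning linear forests, each with degree $1$ on $P\cup P'$ and degree $2$ on $W$.
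\end{lemma}
\begin{proof}
Choose an integer $K$ with $1/K\ll c$, and put $s=2\cdot K!$ and $\kappa=1/(cK)$. Let $1/r\ll\eta\ll1/s$. By Lemma~\ref{lem:cells}, split $W$ into $W_1,\dots,W_K$ so that all in- and outneighbourhoods in $W$ are divided evenly up to $\eta r$. Fix a linear order of $W$. We obtain $s$ linear orders $\alpha$ by arranging the parts in any order, and using either the fixed order inside all parts or its reverse inside all parts.

It suffices to split $B$ into digraphs $B_\alpha$ such that $B_\alpha^*$ is $r/s$-regular and all arcs of $B_\alpha$ inside $W$ go forwards in $\alpha$. Indeed, K\"onig's theorem then splits $B_\alpha^*$ into perfect matchings. As $B_\alpha$ is acyclic, each of them corresponds to a linear forest of the required kind.

Write $t(z)\ge cr$ for the degree of $z$ in $T^*$. We place the arcs independently into digraphs $F'_\alpha$ and $R_{\alpha\beta}$, as follows.
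\begin{itemize}
\item An arc from $W_i$ to $W_j$, where $j\ne i$, goes to $F'_\alpha$ for a uniformly random one of the $s/K$ orders in which $W_j$ immediately follows $W_i$.
\item An arc inside a part goes to $F'_\alpha$ for a uniformly random one of the $s/2$ orders in which it goes forwards.
\item An arc from $P$ to $v\in W_i$ goes to $F'_\alpha$ with probability $(r-t(v^-))/(s\,t(v^-))$, for each $\alpha$ in which $W_i$ is first. An arc from $v\in W_i$ to $P'$ is treated in the same way, using $v^+$ and the orders in which $W_i$ is last.
\item With the remaining probability, which is at least $1-\kappa$, an arc of $T$ goes to $R_{\alpha\beta}$ for a uniformly random pair of distinct orders.
\end{itemize}
For $z\in W^+\cup W^-$, the expected degree of $z$ in $(F'_\alpha)^*$ is $(r-t(z))/s+O(r/(Ks))$. This holds whether or not its part is first or last in $\alpha$. For $z\in P^+\cup P'^-$, we have $t(z)=r$ and the expected degree is $O(\kappa r/s)$. By Lemma~\ref{lem:edges}, we may therefore assume that the degrees of every $z$ in $(F'_\alpha)^*$ and $R_{\alpha\beta}^*$ are, respectively,
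\[
\frac{r-t(z)+O(\kappa r)}s\qquad\text{and}\qquad\frac{t(z)+O(\kappa r)}{\binom s2}.
\]
We may also assume that each $R_{\alpha\beta}^*$ is a $cr/s^2$-edge-expander.

Now solve \eqref{eq:share} on $V(B^*)$, with $f_\alpha=r/s$ and with all orders allowed at every vertex. The errors are $O(\kappa r/s)$. So \eqref{eq:sol} gives functions $g_{\alpha\beta}=d_{\alpha\beta}/2+O(\kappa r/s^2)$, each having equal sums on the two sides. Fix one order $\alpha_0$. Round the functions of the pairs not containing $\alpha_0$ so that their sums on the two sides stay equal, and let \eqref{eq:share} determine the rest. All functions are now integral with equal sums on the two sides, and no value has changed by more than $s$. As $\kappa\ll c$, Lemma~\ref{lem:flow} with all weights $1/2$ divides each $R_{\alpha\beta}$ as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dec}}
Choose $1/d\ll\eta\ll\theta\ll1/k\ll\gamma$, where $k$ is prime and $1/\theta$ is a multiple of $k^2$. Put $s_0=k^2+k$, and let $s$ be given by Lemma~\ref{lem:forests} for $c=\theta^3$. Let $G$ be a $(d,\gamma,0)$-expander on $V$.

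If $d$ is odd, then $|V|$ is even, and we remove a perfect matching taken from a Hamilton cycle given by Theorem~\ref{thm:abs}. We then remove fewer than $s_0s$ Hamilton cycles to make the degree divisible by $2s_0s$. So we may assume that $G$ is a $(d,\gamma/2,0)$-expander and that $r=d/(2s_0)$ is a multiple of $s$.

\emph{Vertex sets.} Apply Lemma~\ref{lem:cells} to $G$ and its neighbourhoods to get $1/\theta$ cells. Group them equally into $k^2$ \emph{blocks}, indexed by the points of the affine plane over $\mathbb F_k$. For each of the $s_0$ lines $\alpha$, let $X_\alpha$ be the union of its blocks and let $W_\alpha=V\sm X_\alpha$. Each vertex lies in $k+1$ of the sets $X_\alpha$. Choose two cells $P_\alpha,P'_\alpha\subseteq X_\alpha$ of equal size, with all $2s_0$ cells distinct, and put $I_\alpha=P_\alpha\cup P'_\alpha$.

\emph{Edges at the ends of the forests.} Let $T^0_\alpha$ consist of all edges from $P_\alpha$ to $W_\alpha\cup P'_\alpha$ and from $P_\alpha\cup W_\alpha$ to $P'_\alpha$, directed in this way. By \eqref{eq:pair} and Proposition~\ref{prop:basic}(d), its bipartite graph on $(P_\alpha\cup W_\alpha)^+\cup(W_\alpha\cup P'_\alpha)^-$ is a $\gamma\theta^2d/800$-edge-expander. Assign every edge of $G$ to at most one line, choosing each line with probability $k^{-3}$. By Lemma~\ref{lem:edges}, we get edge-disjoint $T_\alpha\subseteq T_\alpha^0$ of maximum degree at most $r$ such that $T_\alpha^*$ is a $\theta^3r$-edge-expander. Add unused edges between $I_\alpha$ and $W_\alpha\sm\bigcup_\beta I_\beta$, directed as in $T_\alpha^0$, until every vertex of $I_\alpha$ has degree exactly $r$ in $T_\alpha$. Every other vertex has degree at most $3\theta d$ in $T_\alpha$, so $\bigcup_\alpha T_\alpha$ has maximum degree at most $2r$.

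\emph{Absorbers.} Let $H_\alpha$ consist of the unused edges inside $X_\alpha$ that join different blocks. Two points lie on only one line, so these graphs are edge-disjoint. By \eqref{eq:pair} and Proposition~\ref{prop:basic}(b), $H_\alpha$ is a $(d/k,\gamma/200,O(1/k))$-expander, even after deleting any subgraph of maximum degree $2r\le d/k^2$. Repeated use of Theorem~\ref{thm:abs} gives $r/2$ edge-disjoint $I_\alpha$-absorbers in $H_\alpha$. Their union has degree $r$ on $I_\alpha$ and degree $2r$ on $X_\alpha\sm I_\alpha$.

\emph{The remaining edges.} The unused edges form a $(d,\gamma/4,O(1/k))$-expander $G'$. Put $f_\alpha=0$ on $X_\alpha$ and $f_\alpha=2r-d_{T_\alpha}$ on $W_\alpha$. At any vertex, the value of $f_\alpha$, the degree in $T_\alpha$ and the degree in the absorbers of $\alpha$ add up to $2r$. Hence $\sum_\alpha f_\alpha=d_{G'}$. As $|P_\alpha|=|P'_\alpha|$, the digraph $T_\alpha$ has equally many arcs entering and leaving $W_\alpha$, so $f_\alpha$ has even sum. Lemma~\ref{lem:split} decomposes $G'$ into $f_\alpha$-factors $F_\alpha$, each a $\gamma d/(32s_0)$-edge-expander on $W_\alpha$.

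On $W_\alpha$, let $b$ be the indegree minus the outdegree in $T_\alpha$. Then $b$ sums to zero, $|b|\le3\theta d$ and $b\equiv f_\alpha\pmod2$. By Lemma~\ref{lem:orient}, we can orient $F_\alpha$ so that every vertex of $W_\alpha$ has indegree and outdegree $r$ in $F_\alpha\cup T_\alpha$. Lemma~\ref{lem:forests} decomposes $F_\alpha\cup T_\alpha$ into $r$ linear forests with set of ends $I_\alpha$ and set of inner vertices $W_\alpha$.

Give two of these forests to each of the $r/2$ absorbers of $\alpha$. The two forests define pairings of $I_\alpha$, so their union with the absorber splits into two Hamilton cycles of $G$. Every edge has now been used exactly once.\qed

\section{Concluding remarks}\label{sec:con}
First, when $d$ is odd, the perfect matching in our decomposition lies in a Hamilton cycle. So the graphs of Theorem~\ref{thm:main} can be covered by $\lceil d/2\rceil$ Hamilton cycles. This is optimal and sharpens the bound $(1+\eps)d/2$ of~\cite{DKL}. When $n$ is even, these graphs also have $1$-factorisations.

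Second, some lower bound on the degree is necessary, as the Petersen graph shows. We have not tried to optimise $d_0$.
\begin{question}
Does Theorem~\ref{thm:main} hold with $d_0$ polynomial in $1/\gamma$?
\end{question}

Third, our absorber uses that the graph is undirected. At a vertex of degree $3$ in Lemma~\ref{lem:wires}, colour $2$ may take any two of the three edges, and no orientation is consistent with all three choices.
\begin{question}
Let $d$ be large in terms of $\gamma$. Does every $d$-regular digraph $H$ for which $H^*$ is a $\gamma d$-edge-expander decompose into directed Hamilton cycles?
\end{question}

\end{document}
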